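\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\numberwithin{equation}{subsection}
\swapnumbers

\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\op}{^{\mathsf{op}}}
\newcommand{\Add}{\mathsf{Add}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Sp}{\mathsf{Sp}}
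\newcommand{\Mot}{\mathsf{Mot}}
\newcommand{\NMix}{\mathsf{NMix}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Trace maps and d\'evissage]{Trace maps and d\'evissage for smooth proper spectral categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dundas--Goodwillie--McCarthy theorem and Quillen's d\'evissage theorem for noetherian rings hold with coefficients in an arbitrary smooth and proper category over a connective commutative ring spectrum. The category is not assumed to be connective, to carry a $t$-structure, or to come from geometry. It follows that the algebraic $K$-theory of every smooth and proper dg category over a regular noetherian ring is homotopy invariant. Over such a ring, Kontsevich's noncommutative mixed motives therefore embed fully faithfully into $\bbA^1$-invariant motives. We also deduce that the passage from smooth proper spectral categories to dg categories is conservative on motives.
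\end{abstract}

\maketitle
\tableofcontents

%-----------------------------------------------------------------------
\section{Introduction}
%-----------------------------------------------------------------------
\subsection*{Smooth proper categories}
Tabuada showed in \cite{Matrix} that the invariants $K$, $THH$ and $TC$ of spectral categories factor through a single additive category $\Add$, and he used this to produce trace maps. The objects of $\Add$ which play the role of smooth projective varieties are the {\em smooth and proper} categories. For two of them one has
$$\Add(\cC,\cD)=K_0(\cC\op\otimes\cD)\,,$$
and $\cC\op\otimes\cD$ is again smooth and proper. To compute morphisms between these noncommutative motives is thus to compute the $K$-theory of smooth proper categories.

Two basic tools for computing $K$-theory are the theorem of Dundas, Goodwillie and McCarthy \cite{DGM} and the d\'evissage theorem of Quillen \cite{Quillen}. The first requires connective rings, and the second requires abelian categories. A smooth proper category comes with neither: it consists of the perfect modules over a ring spectrum which may have homotopy in both positive and negative degrees. In this article we show that both tools are nevertheless available.

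Let $R$ be a connective commutative ring spectrum, and write $\otimes$ for $\otimes_R$. The case $R=\bbS$ is that of spectral categories, and the case of an ordinary commutative ring is that of dg categories.

\subsection*{Trace maps}
Having trace maps at one's disposal, one would like to know what they detect.

\smallskip
{\it Question (1): How much of the $K$-theory of a smooth proper category is computed by the cyclotomic trace?}
\smallskip

A map of connective ring spectra is a {\em nilpotent extension} if on $\pi_0$ it is surjective with nilpotent kernel. Our first main theorem says that the trace computes the entire infinitesimal part of $K$-theory.

\begin{theorem*}{(\ref{thm:trace})}
Let $\cC$ be a smooth and proper $R$-linear category. For every nilpotent extension $A\to B$ of connective associative $R$-algebras, the square
$$\xymatrix{
K(\cC\otimes A)\ar[r]\ar[d] & TC(\cC\otimes A)\ar[d]\\
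K(\cC\otimes B)\ar[r] & TC(\cC\otimes B)}$$
is cartesian.
\end{theorem*}

One may take $A=R$, so that $\cC$ is an arbitrary smooth proper deformation of $\cC\otimes B$. A class in $K_0(\cC\otimes B)$ then deforms if and only if its trace does. The extension $\bbS\to\bbZ$ expresses the $K$-theory of a smooth proper spectral category in terms of $TC$ and of the $K$-theory of the associated dg category.

\subsection*{D\'evissage and homotopy invariance}
The $K$-theory of a smooth variety is homotopy invariant and has localization sequences. Both facts come from d\'evissage for coherent sheaves.

\smallskip
{\it Question (2): Does the $K$-theory of an arbitrary smooth proper category behave in the same way?}
\smallskip

For a noetherian connective algebra $A$, let $\Coh(A)$ be the category of $A$-modules whose total homotopy is finitely generated over $\pi_0A$. Our second main theorem answers Question (2) affirmatively.

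\begin{theorem*}{(\ref{thm:devissage}, \ref{thm:homotopy})}
Let $\cC$ be a smooth and proper $R$-linear category. For every nilpotent extension $A\to B$ of noetherian connective $R$-algebras, the maps
$$K(\cC\otimes\Coh(B))\too K(\cC\otimes\Coh(A))\too K(\cC\otimes\Coh(A[t]))$$
are equivalences.
\end{theorem*}

\begin{corollary*}{(\ref{cor:regular})}
Let $\cC$ be a smooth and proper dg category over a regular noetherian ring $R$. Then $K(\cC)\simeq K(\cC[t_1,\dots,t_n])$ for all $n$, and $K(\cC)\simeq KH(\cC)$. If $R$ is a discrete valuation ring with residue field $k$ and fraction field $F$, there is a fibre sequence
$$K(\cC\otimes k)\too K(\cC)\too K(\cC\otimes F)\,.$$
\end{corollary*}

Already over a field, homotopy invariance fails if either smoothness or properness is dropped (\ref{rk:sharp}).

\subsection*{Noncommutative motives}
Let $\NMix(R)$ be the thick subcategory of localizing motives generated by the smooth proper categories. This is Kontsevich's category of noncommutative mixed motives \cite{Kontsevich}.

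\begin{corollary*}{(\ref{cor:A1}, \ref{cor:conservative})}
If $R$ is a regular noetherian ring, then $\bbA^1$-localization is fully faithful on $\NMix(R)$. If $R\to R'$ is a nilpotent extension of connective commutative ring spectra, then $\NMix(R)\to\NMix(R')$ is conservative.
\end{corollary*}

In particular, a morphism of $\Add$ between smooth proper spectral categories is invertible as soon as it becomes so for the associated dg categories over $\bbZ$.

\subsection*{Method}
Since $\cC$ is dualizable, $K(\cC\otimes-)$ commutes with infinite products. We turn this into a uniform estimate, with no explicit rate: a sufficiently connective map of algebras has highly connective relative $K$-theory with coefficients in $\cC$ (\ref{prop:convergent}). We then show that any such estimate improves itself. Let $\kappa(c)$ be the best connectivity bound valid for all $c$-connective maps. Using upper triangular matrices, we obtain
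$$\kappa(c+1)\geq\kappa(c)+1\qquad\text{and}\qquad\kappa(c)\geq\kappa(2c+2)-1$$
for the fibre of the trace, and $\kappa(c)\geq\kappa(c+1)+1$ for coherent modules. In both cases the inequalities force $\kappa=\infty$.

\subsection*{Related works}
For perfect complexes on a smooth proper scheme, the two theorems reduce to the classical ones by Zariski descent, and they pass to every category whose motive is built from such. No hypothesis of this kind is made here.

Trace methods were extended to categories with a bounded weight structure by Elmanto--Sosnilo \cite{ES}, and to categories with a $c$-structure by Levy--Sosnilo \cite{LS}. The latter is the closest earlier work. It resolves a category by connective rings, using the $c$-structure, whereas we construct no resolution of $\cC$. For $\cC=\Perf(R)$, our second theorem goes back to Quillen \cite{Quillen} and Barwick--Lawson \cite{BaL}. Burklund--Levy \cite{BuL} proved d\'evissage results for coconnective rings, and Efimov \cite{EfHeart} proved the theorem of the heart for $KH$ and pointed out its duality with \cite{DGM}. These results rest on a $t$-structure on the category whose $K$-theory is taken.

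We borrow several ideas. The excision theorem of Land--Tamme \cite{LT,LT2} is used throughout, and a descending induction based on it appears in \cite[Lemma~3.3]{LMMT}. For weight structures, Proposition~\ref{prop:bounded} is due to C\'ordova Fedeli \cite[Prop.~2.10]{CF}; see also \cite[Cor.~7.11]{EfLim}. Deducing nil-invariance from the vanishing of a derivative is the strategy of Goodwillie and McCarthy. Its usual implementations \cite{DGM,Raskin} use analyticity or commutation with geometric realizations, and Theorem~\ref{thm:criterion} needs neither.

%-----------------------------------------------------------------------
\section{Preliminaries}
%-----------------------------------------------------------------------
\subsection{Notations}
We use the language of $\infty$-categories \cite{HA} and fix a connective $\mathbb{E}_\infty$-ring $R$. An {\em algebra} is an $\mathbb{E}_1$-algebra in $R$-modules. Modules are right modules, bimodules are $R$-linear, and $\Hom$ denotes the mapping spectrum. A spectrum is {\em $d$-connective} if its homotopy vanishes in degrees $<d$, and a map is $d$-connective if its fibre is. For an $A$-bimodule $M$, we write $A\oplus M$ for the trivial square-zero extension and $T_A(M)$ for the tensor algebra. The algebras $A[t]$ and $A[t^{\pm1}]$ are the monoid algebras of $\bbN$ and $\bbZ$.

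Let $\Cat_R$ be the $\infty$-category of small idempotent complete stable $R$-linear $\infty$-categories. For $R=\bbS$ it is the localization of spectral categories at the Morita equivalences \cite{Matrix,BGT}. Verdier quotients are always idempotent completed. We put $\cD[t]=\cD\otimes\Perf(R[t])$, and likewise for $\cD[t^{\pm1}]$; more generally, $\cD\otimes A$ stands for $\cD\otimes\Perf(A)$.

A category $\cC\in\Cat_R$ is {\em smooth and proper} if $\cC\simeq\Perf(\Lambda)$ for an algebra $\Lambda$ which is perfect both as an $R$-module and as a $\Lambda$-bimodule. Such a category is a dualizable object of $\Cat_R$, with dual $\cC\op$.

\subsection{Review on localizing invariants}\label{sub:loc}
A {\em localizing invariant} is a functor $E\colon\Cat_R\to\Sp$ which sends each sequence $\cD'\to\cD\to\cD/\cD'$, with $\cD'$ a thick subcategory, to a fibre sequence. It is {\em finitary} if it also preserves filtered colimits. We write $E(A)=E(\Perf(A))$. If $A'$ is an algebra augmented over $A$, such as $A\oplus M$ or $T_A(M)$, we write $\tE(A')=\fib(E(A')\to E(A))$. For $\cC\in\Cat_R$, the functor $E_\cC:=E(\cC\otimes-)$ is again localizing. The symbol $K$ denotes nonconnective $K$-theory.

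Let $\bbP^1$ be the projective line glued from $R[t]$ and $R[t^{-1}]$. By \cite[Thm.~7.2.2.1]{SAG}, the line bundles $\cO$ and $\cO(-1)$ induce an equivalence
\begin{equation}\label{eq:P1}
E(\cD)\oplus E(\cD)\stackrel{\sim}{\too}E(\cD\otimes\Perf(\bbP^1))\,.
\end{equation}
The restrictions $\cD\otimes\Perf(\bbP^1)\to\cD[t]$ and $\cD[t^{-1}]\to\cD[t^{\pm1}]$ are quotient functors with the same kernel. Hence $E(\cD[t^{\pm1}])$ is the pushout of $E(\cD[t])$ and $E(\cD[t^{-1}])$ under \eqref{eq:P1}. Since $\cO$ and $\cO(-1)$ agree on each chart, we get the familiar fact that
\begin{equation}\label{eq:Bass}
\Sigma E(\cD)\ \text{ is a retract of }\ E(\cD[t^{\pm1}]),\ \text{ naturally in }\cD.
\end{equation}

\begin{definition}
A localizing invariant is {\em tame} if it is finitary and preserves countable products.
\end{definition}

\begin{lemma}\label{lem:tame}
If $\cC$ is smooth and proper, then $K_\cC$ is tame.
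\end{lemma}
\begin{proof}
As $\cC$ is dualizable, $\cC\otimes-$ preserves limits and colimits. The functor $K$ is finitary, and it preserves products of stable $\infty$-categories by a theorem of Kasprowski--Winges \cite[Thm.~1.3]{KW}.
\end{proof}

\subsection{Square-zero extensions}\label{sub:sz}
A {\em square-zero extension} $A\to B$ with fibre $I$ is a pullback $A=B\times_{B\oplus\Sigma I}B$ of the inclusion $B\to B\oplus\Sigma I$ along a section of the projection. It becomes trivial after pullback to $A$, that is, $A\times_BA\simeq A\oplus I$ over $A$. We need two consequences of \cite[Thm.~7.4.1.26]{HA}.
\begin{itemize}
\item[Z1)] A surjection of discrete algebras whose kernel has square zero is a square-zero extension.
\item[Z2)] Let $f\colon A\to B$ be a $c$-connective map of connective algebras, $c\geq1$. In its relative Postnikov tower $A\to\cdots\to B_{c+1}\to B_c=B$, the map $A\to B_n$ is $n$-connective, and $B_{n+1}\to B_n$ is a square-zero extension with fibre $\Sigma^n\pi_n\fib(f)$.
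\end{itemize}

\subsection{Upper triangular matrices}\label{sub:LT}
Consider a pullback square of algebras
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{A\ar[r]\ar[d]&B\ar[d]\\ A'\ar[r]&B'}}
\end{equation}
and put $I=\fib(A\to A')$ and $J=\fib(A\to B)$. The triangular matrix algebra
$$\Theta=\begin{pmatrix}B&B'\\0&A'\end{pmatrix}$$
is the sum of two right modules $P_1$, $P_2$ with $\End(P_1)=A'$, $\End(P_2)=B$, $\Hom(P_1,P_2)=B'$ and $\Hom(P_2,P_1)=0$. Let $\sigma\colon P_1\to P_2$ correspond to $1\in B'$, and let $L=\fib(\sigma)$. Then $\End(L)=A$. In the quotient of $\Perf(\Theta)$ by the thick subcategory generated by $L$, the objects $P_1$ and $P_2$ become equivalent. Let $B^\odot$ be their common endomorphism algebra, so that the quotient is $\Perf(B^\odot)$.

\begin{theorem}{(Land--Tamme \cite[Main Theorem]{LT}, \cite[\S2.2 and Thm.~D]{LT2})}\label{thm:LT}
\begin{itemize}
\item[(1)] The square \eqref{eq:square} factors through an algebra map $B^\odot\to B'$, whose underlying map is the multiplication $A'\otimes_AB\to B'$.
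\item[(2)] Every localizing invariant sends the square formed by $A$, $B$, $A'$, $B^\odot$ to a cartesian square.
\item[(3)] For every algebra $H$, every $H$-bimodule $M$ and every localizing invariant $E$, one has $\tE(H\oplus M)\simeq\Omega\tE(T_H(\Sigma M))$.
\end{itemize}
\end{theorem}

Comparing the cofibre sequences $I\otimes_AB\to B\to A'\otimes_AB$ and $I\to B\to B'$, we see that the fibre of $B^\odot\to B'$ is the cofibre of $I\otimes_AB\to I$. The latter map has a section with cofibre $\Sigma I\otimes_AJ$. Therefore
\begin{equation}\label{eq:fibre}
\fib(B^\odot\to B')\simeq\Sigma^2I\otimes_AJ\,.
\end{equation}

\begin{remark}\label{rk:trunc}
A localizing invariant is {\em truncating} if it inverts the $1$-connective maps of connective algebras. It then inverts all nilpotent extensions \cite{LT}. Indeed, it suffices to treat a square-zero extension $A=B\times_{B\oplus\Sigma I}B$ of discrete algebras. By \eqref{eq:fibre}, $B^\odot$ is connective with $\pi_0B^\odot=B$, and \ref{thm:LT}(2) applies.
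\end{remark}

%-----------------------------------------------------------------------
\section{Infinite products}
%-----------------------------------------------------------------------
The goal of this section is Corollary~\ref{cor:uniform}, which is the source of our uniform estimates in $K$-theory.

\subsection{Bounded sequences}
Let $\cD\in\Cat_R$ carry a bounded weight structure \cite{Bondarko} or a bounded $t$-structure, indexed homologically. Let $\cD_{[a,b]}$ consist of the objects with weights, resp.\ homotopy, in the interval $[a,b]$. These subcategories exhaust $\cD$, are closed under extensions and retracts, and satisfy $\Sigma\cD_{[a,b]}=\cD_{[a+1,b+1]}$. Truncation yields two further properties.
\begin{itemize}
\item[T1)] For $a\leq m\leq b$, each object of $\cD_{[a,b]}$ is an extension, in some order, of an object of $\cD_{[a,m]}$ and an object of $\cD_{[m+1,b]}$.
\item[T2)] Let $m\leq m'$, $x\in\cD_{\leq m'}$ and $y\in\cD_{\geq m}$. Every map $x\to y$ in the case of a weight structure, and every map $y\to x$ in the case of a $t$-structure, factors through an object of $\cD_{[m,m']}$.
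\end{itemize}

Let $(\cD_n)_{n\geq1}$ be such categories, all of the same one of the two types. Put $\Pi=\prod_n\cD_n$. Let $\Pi^b\subset\Pi$ consist of the sequences $(x_n)$ for which there is an integer $e$, independent of $n$, with $x_n\in(\cD_n)_{[-e,e]}$.

\begin{proposition}\label{prop:bounded}
For every finitary localizing invariant $E$, the map $E(\Pi^b)\to E(\Pi)$ is an equivalence.
\end{proposition}
\begin{proof}
In this proof $a,b,c,m$ denote sequences of integers, ordered termwise. For $a\leq b$ define a thick subcategory
$$\Pi[a,b]=\{(x_n)\in\Pi\ :\ \text{for some }e,\ x_n\in(\cD_n)_{[a_n-e,\,b_n+e]}\text{ for all }n\}\,,$$
and write $E[a,b]=E(\Pi[a,b])$. Thus $\Pi^b=\Pi[0,0]$. We make two observations.

(i) {\em For $a\leq b\leq c$, the spectrum $E[a,c]$ is the pushout of $E[a,b]$ and $E[b,c]$ under $E[b,b]$.} By T1), the full subcategories $\Pi[a,b]/\Pi[b,b]$ and $\Pi[b,c]/\Pi[b,b]$ generate $\Pi[a,c]/\Pi[b,b]$. By T2), all maps between $\Pi[a,b]$ and $\Pi[b,c]$ in one of the two directions factor through $\Pi[b,b]$. Both categories contain $\Pi[b,b]$, so the calculus of fractions shows that the two quotients are semi-orthogonal. The claim follows by additivity.

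(ii) {\em Let $m\geq0$ be a sequence of even integers. The inclusion and the termwise shift $\Sigma^{-m}$ induce homotopic maps $E[b,c]\to E[b-m,c]$.} Consider the exact functor $S\colon\Pi[b,c]\to\Pi[b-m,c]$ given by
$$S(x)_n=\bigoplus_{0\leq j<m_n/2}\Sigma^{-2j}x_n\,.$$
We have $S\oplus\Sigma^{-m}\simeq\mathrm{incl}\oplus\Sigma^{-2}S$, and $E(\Sigma^{-2}S)\simeq E(S)$ by additivity. The claim follows.

Now let $a\geq0$ be a sequence of even integers, and put $W=\cofib(E[a,a]\to E[a,2a])$. By (i) there is a cofibre sequence
$$E[0,a]\stackrel{\alpha}{\too}E[0,2a]\stackrel{\beta}{\too}W\,.$$
By (ii), the map $E[a,a]\to E[0,a]$ is homotopic to the one induced by $\Sigma^{-a}$, and so it extends over $E[a,2a]$. Hence $\alpha$ has a retraction, and $\beta$ has a section. On the other hand, (i) also identifies $W$ with the cofibre of $E[-2a,a]\to E[-2a,2a]$, and $\beta$ factors through $E[0,2a]\to E[-2a,2a]$. By (ii) this last map is homotopic to the one induced by $\Sigma^{-2a}$, which factors through $E[-2a,a]$. So $\beta$ is null, and $W=0$.

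After a shift, this says that $E[0,0]\to E[0,a]$ is an equivalence for every even $a\geq0$. Applied to $2a$, it shows that $\Sigma^{-a}\colon E[0,0]\to E[-a,a]$ is an equivalence. By (ii), so is the map induced by the inclusion. Finally, $\Pi$ is the filtered union of the $\Pi[-a,a]$.
\end{proof}

\subsection{Asymptotic equivalences}
\begin{corollary}\label{cor:uniform}
Let $F_n\colon\cD_n\to\cD'_n$, $n\geq1$, be weight exact functors between categories with bounded weight structures, or $t$-exact functors between categories with bounded $t$-structures. Suppose that $F_n$ is essentially surjective on hearts, and induces isomorphisms on $\pi_j\Hom(x,y)$ for $x,y$ in the heart and $|j|<n$. Let $E$ be tame and $d\in\bbZ$. Then $\pi_d\fib(E(F_n))=0$ for all but finitely many $n$.
\end{corollary}
\begin{proof}
By T1), the category $\Pi^b/\bigoplus_n\cD_n$ is generated by the sequences of objects of the hearts. For two such sequences $x,y$, the group $\pi_j\Hom(x,y)$ in this quotient is
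$$\prod_n\pi_j\Hom(x_n,y_n)\Big/\bigoplus_n\pi_j\Hom(x_n,y_n)\,.$$
The same holds for the $\cD'_n$. So the $F_n$ induce an equivalence between the two quotients. By tameness and Proposition~\ref{prop:bounded}, $E$ sends this equivalence to the map
$$\prod_nE(\cD_n)\Big/\bigoplus_nE(\cD_n)\too\prod_nE(\cD'_n)\Big/\bigoplus_nE(\cD'_n)\,.$$
Therefore the sum of the groups $\pi_d\fib(E(F_n))$ equals their product.
\end{proof}

%-----------------------------------------------------------------------
\section{Coherent modules}
%-----------------------------------------------------------------------
\subsection{Polynomial extensions}
An algebra $A$ is {\em noetherian} if it is connective, $\pi_0A$ is right noetherian, and each $\pi_jA$ is a finitely generated right $\pi_0A$-module. Over such an algebra, a module is almost perfect exactly when it is bounded below and has finitely generated homotopy groups \cite[Prop.~7.2.4.17]{HA}. If $x$ is almost perfect, then $\Hom(x,-)$ commutes with filtered colimits of modules which are uniformly bounded above. The bounded almost perfect modules form the category $\Coh(A)\in\Cat_R$. It has a bounded $t$-structure, whose heart consists of the finitely generated $\pi_0A$-modules. A map $A\to B$ of noetherian algebras which is surjective on $\pi_0$ induces a $t$-exact restriction functor $\Coh(B)\to\Coh(A)$.

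\begin{lemma}\label{lem:poly}
For $A$ noetherian, we have $\Coh(A)[t]\simeq\Coh(A[t])$ and $\Coh(A)[t^{\pm1}]\simeq\Coh(A[t^{\pm1}])$.
\end{lemma}
\begin{proof}
We treat the first case; the second is identical. For $x,y\in\Coh(A)$ we have $\Hom_{A[t]}(x[t],y[t])=\bigoplus_{\bbN}\Hom_A(x,y)$, so the natural functor is fully faithful. Let $N$ lie in the heart of $\Coh(A[t])$. It is the cofibre of the map $N[t]\to N[t]$ given by the difference of the two actions of $t$. Hence $N$ is the filtered colimit of the cofibres of $N_0[t]\to(N_0+N_0t)[t]$, where $N_0$ runs over the finitely generated $\pi_0A$-submodules of $N$. These cofibres are uniformly bounded, so $N$ is a retract of one of them.
\end{proof}

\subsection{Excision}
The following is a dual form of Theorem~\ref{thm:LT}(2).

\begin{proposition}\label{prop:dualLT}
Suppose that in \eqref{eq:square} all four algebras are noetherian and all four maps are surjective on $\pi_0$. Then $B^\odot$ is noetherian with $\pi_0B^\odot=\pi_0B'$, and for every localizing invariant $E$
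$$\cofib\big(E(\Coh(A'))\to E(\Coh(A))\big)\simeq\cofib\big(E(\Coh(B^\odot))\to E(\Coh(B))\big)\,.$$
\end{proposition}
\begin{proof}
The first claim follows from \eqref{eq:fibre}, because $A'\otimes_AB$ is an almost perfect $B$-module.

A $\Theta$-module $X$ consists of an $A'$-module $X_1=\Hom(P_1,X)$, a $B$-module $X_2=\Hom(P_2,X)$, and a map $X_2\otimes_BB'\to X_1$. The algebra $\Theta$ is noetherian, and $X$ is coherent exactly when $X_1$ and $X_2$ are. The functor
$$q=\Hom(L,-)\colon\Mod(\Theta)\too\Mod(A)\,,\qquad q(X)=\cofib(\sigma^*\colon X_2\to X_1)$$
preserves coherent modules. It has the fully faithful left adjoint $i=-\otimes_AL$. Its kernel is $\Mod(B^\odot)$, and on this kernel $X_1$ and $X_2$ are given by restriction of scalars. We claim that $q$ induces an equivalence
\begin{equation}\label{eq:quotient}
\Coh(\Theta)/\Coh(B^\odot)\stackrel{\sim}{\too}\Coh(A)\,.
\end{equation}

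Let $Y\in\Coh(A)$. The module $iY$ is almost perfect, so its truncations $\tau_{<j}iY$ are coherent. Since $qiY=Y$ is bounded, the map $\sigma^*$ for $iY$ is an isomorphism on homotopy groups in large degrees. For $j\gg0$ we get $q(\tau_{\geq j}iY)=0$, and so $q(\tau_{<j}iY)=Y$. This proves essential surjectivity.

Let $X\in\Coh(\Theta)$. For $j\gg0$ the counit $iqX\to X$ factors through $X^{(j)}=\tau_{<j}iqX$, and the fibre of $X^{(j)}\to X$ lies in $\Coh(B^\odot)$. For every $Z\in\Coh(\Theta)$, the boundedness of $Z$ gives
$$\colim_j\Hom(X^{(j)},Z)=\Hom(iqX,Z)=\Hom(qX,qZ)\,.$$
In particular the left-hand side vanishes for $Z\in\Coh(B^\odot)$. It therefore computes the mapping spectrum from $X$ to $Z$ in the Verdier quotient. This proves \eqref{eq:quotient}.

The natural cofibre sequence $(X_1,0)\to X\to(0,X_2)$ is a semi-orthogonal decomposition of $\Coh(\Theta)$. So \eqref{eq:quotient} yields a cofibre sequence
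$$E(\Coh(B^\odot))\too E(\Coh(A'))\oplus E(\Coh(B))\too E(\Coh(A))\,,$$
all of whose components are restriction maps, up to sign. The proposition follows.
\end{proof}

%-----------------------------------------------------------------------
\section{Uniform connectivity}
%-----------------------------------------------------------------------
\subsection{Relative terms}
Let $E$ be a localizing invariant. We treat two settings at once. In each of them we specify a class of {\em allowed} algebras, and a spectrum $\rho(f)$ for every map $f\colon A\to B$ of allowed algebras which is surjective on $\pi_0$.
\begin{itemize}
\item[(P)] The connective algebras are allowed, and $\rho(f)=\fib(E(A)\to E(B))$.
\item[(C)] The noetherian algebras are allowed, and
$$\rho(f)=\cofib\big(E(\Coh(B))\to E(\Coh(A))\big)\,.$$
\end{itemize}
The following rules hold in both settings, the second by \ref{thm:LT}(2) and \ref{prop:dualLT}.
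\begin{itemize}
\item[R1)] The spectrum $\rho(gf)$ is an extension, in some order, of $\rho(f)$ and $\rho(g)$.
\item[R2)] If \eqref{eq:square} consists of allowed algebras and of maps which are surjective on $\pi_0$, then $B^\odot$ is allowed and $\rho(A\to A')\simeq\rho(B\to B^\odot)$.
\end{itemize}

\begin{definition}
For $c\geq1$, let $\kappa(c)\in\bbZ\cup\{\pm\infty\}$ be the supremum of the integers $d$ such that $\rho(f)$ is $d$-connective for {\em every} $c$-connective map $f$ of allowed algebras. The function $\kappa$ is non-decreasing. We say that $E$ is {\em convergent}, in the setting (P) or (C), if $\kappa(c)\to\infty$ as $c\to\infty$.
\end{definition}

\begin{proposition}\label{prop:convergent}
A tame invariant is convergent in both settings.
\end{proposition}
\begin{proof}
Suppose not. Then there are an integer $d$ and $n$-connective maps $f_n\colon A_n\to B_n$, for $n\geq1$, such that $\pi_{j_n}\rho(f_n)\neq0$ for some $j_n\leq d$. Adjoin $d-j_n$ Laurent variables to $A_n$ and $B_n$. By \eqref{eq:Bass}, together with Lemma~\ref{lem:poly} in the setting (C), we may thus assume that $\pi_d\rho(f_n)\neq0$ for all $n$. This contradicts Corollary~\ref{cor:uniform}, once we have checked its hypotheses.

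In the setting (P), the category $\Perf(A_n)$ has a bounded weight structure whose heart consists of the retracts of finite free modules. Extension of scalars is weight exact. It is essentially surjective on hearts because $\pi_0f_n$ is an isomorphism. On mapping spectra between objects of the heart it induces retracts of finite sums of copies of $f_n$, and hence isomorphisms on $\pi_j$ for $j<n$.

In the setting (C), restriction is $t$-exact and is an equivalence on hearts. Let $x,y$ lie in the heart. The map $\Hom_{B_n}(x,y)\to\Hom_{A_n}(x,y)$ is induced by $x\otimes_{A_n}B_n\to x$, whose fibre $\Sigma x\otimes_{A_n}\fib(f_n)$ is $(n+1)$-connective. So it is an isomorphism on $\pi_j$ for $j\geq-n$.
\end{proof}

\subsection{Reduction to trivial extensions}
The point of the next lemma is that no connectivity is lost.

\begin{lemma}\label{lem:reduction}
Let $E$ be convergent in one of the two settings, and let $c\geq1$ and $d\in\bbZ$. Suppose that $\rho(A\oplus I\to A)$ is $d$-connective whenever $A$ and $A\oplus I$ are allowed and $I$ is $c$-connective. Then $\kappa(c)\geq d$.
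\end{lemma}
\begin{proof}
We prove $\kappa(n)\geq d$ for all $n\geq c$, by descending induction. For large $n$ this is convergence. Assume that $\kappa(n+1)\geq d$, and let $f\colon A\to B$ be $n$-connective. By Z2), $f$ factors as $A\to H\to B$, where the first map is $(n+1)$-connective and the second is a square-zero extension with fibre $I=\Sigma^n\pi_n\fib(f)$. The algebras $H$ and $H\oplus I$ are allowed.

Consider the pullback square defining $H\times_BH\simeq H\oplus I$, and its algebra $B^\odot$. We obtain a factorization
$$A\too H\too B^\odot\too B$$
of $f$. By R2), $\rho(H\to B^\odot)\simeq\rho(H\oplus I\to H)$, which is $d$-connective by assumption. The first map is $(n+1)$-connective, and the last is $(2n+2)$-connective by \eqref{eq:fibre}. Their relative terms are $d$-connective by induction. We conclude by R1).
\end{proof}

%-----------------------------------------------------------------------
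\section{Cyclotomic trace}
%-----------------------------------------------------------------------
Throughout this section we work in the setting (P).

\subsection{A criterion for truncating invariants}
\begin{notation}
For a localizing invariant $E$, an algebra $H$ and an $H$-bimodule $M$, put
$$\partial E(H;M)=\colim_r\ \Omega^r\tE(H\oplus\Sigma^rM)\,.$$
This is the first Goodwillie derivative of the reduced functor $M\mapsto\tE(H\oplus M)$. In particular it is an exact functor of $M$ \cite[Ex.~6.1.1.28]{HA}.
\end{notation}

\begin{theorem}\label{thm:criterion}
Let $E$ be a convergent localizing invariant such that $\partial E(A;I)=0$ for all connective $A$ and $I$. Then $E$ is truncating.
\end{theorem}
\begin{proof}
Let $A$ be connective and let $I$ be a $c$-connective bimodule, $c\geq1$. The transition map
$$s_I\colon\tE(A\oplus I)\too\Omega\tE(A\oplus\Sigma I)$$
is the map between relative terms induced by the pullback square $A\oplus I=A\times_{A\oplus\Sigma I}A$. Let $B^\odot$ be the algebra attached to this square. By \ref{thm:LT}(2), $s_I$ identifies with $\rho(A\to B^\odot)\to\rho(A\to A\oplus\Sigma I)$. Its cofibre is $\rho(B^\odot\to A\oplus\Sigma I)$. By \eqref{eq:fibre},
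\begin{equation}\label{eq:cofibre}
\cofib(s_I)\ \text{ is }\ \kappa(2c+2)\text{-connective}.
\end{equation}
Since $\kappa(2c+2)\geq\kappa(c)$, the target of $s_I$ is $\kappa(c)$-connective. Every $(c+1)$-connective bimodule is of the form $\Sigma I$, so Lemma~\ref{lem:reduction} gives
\begin{equation}\label{eq:up}
\kappa(c+1)\geq\kappa(c)+1\,.
\end{equation}

Next, $\Sigma\tE(A\oplus I)$ is the cofibre of $\tE(A\oplus I)\to\partial E(A;I)=0$. It is therefore a sequential colimit of iterated extensions of the spectra $\Omega^r\cofib(s_{\Sigma^rI})$, $r\geq0$. By \eqref{eq:cofibre} and \eqref{eq:up}, the $r$-th of these has connectivity at least
$$\kappa(2c+2r+2)-r\geq\kappa(2c+2)\,.$$
A second application of Lemma~\ref{lem:reduction} gives
\begin{equation}\label{eq:down}
\kappa(c)\geq\kappa(2c+2)-1\,.
\end{equation}

Choose $N$ with $\kappa(N)\geq0$. Using \eqref{eq:down} $m$ times and then \eqref{eq:up}, we obtain
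$$\kappa(1)\geq\kappa(2^m)-m\geq2^m-N-m$$
for all large $m$. Hence $\kappa(1)=\infty$, which means that $E$ inverts every $1$-connective map.
\end{proof}

\subsection{Vanishing of the derivative}
The next lemma is a form of the well-known cyclic invariance of $K$-theory with coefficients; compare \cite{HNS}.

\begin{lemma}\label{lem:cyclic}
Let $P$ be an $H$-$A$-bimodule and $Q$ an $A$-$H$-bimodule. For every localizing invariant $E$,
$$\tE(T_H(P\otimes_AQ))\simeq\tE(T_A(Q\otimes_HP))\,.$$
\end{lemma}
\begin{proof}
Let $\Gamma=T_{H\times A}(P\oplus Q)$ and $e=(1,0)$. Then $e\Gamma e=T_H(P\otimes_AQ)$, and
$$\Gamma e\otimes_{e\Gamma e}e\Gamma\simeq(H\oplus Q)\otimes_He\Gamma e\otimes_H(H\oplus P)\,.$$
Multiplication identifies this with the sum of all the terms of $\Gamma$ except the term $A$ of length zero. So $\Perf(A)$ is the quotient of $\Perf(\Gamma)$ by $\Perf(e\Gamma e)$. It is also the quotient of $\Perf(H\times A)$ by $\Perf(H)$. Comparing the two sequences, we get $\tE(e\Gamma e)\simeq\fib(E(\Gamma)\to E(H\times A))$. The same argument applies to $1-e$.
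\end{proof}

\begin{proposition}\label{prop:derivative}
Let $E$ be truncating and let $\cC$ be smooth and proper. Then $\partial E_\cC(A;I)=0$ for all connective $A$ and $I$. Consequently, if $E_\cC$ is convergent, then it is truncating.
\end{proposition}
\begin{proof}
Write $\cC=\Perf(\Lambda)$ and $H=\Lambda\otimes A$, so that $\partial E_\cC(A;I)=\partial E(H;\Lambda\otimes I)$. Since $\Lambda$ is smooth, the $H$-bimodule $\Lambda\otimes I$ lies in the thick subcategory generated by
$$M=\Lambda\otimes\Lambda\otimes I\simeq H\otimes_AI\otimes_AH\,.$$
As $\partial E(H;-)$ is exact, it is enough to show that $\tE(H\oplus\Sigma^rM)=0$ for $r\gg0$. Apply \ref{thm:LT}(3), and then Lemma~\ref{lem:cyclic} with $P=H$ and $Q=\Sigma^{r+1}I\otimes_AH$. This gives
$$\tE(H\oplus\Sigma^rM)\simeq\Omega\tE(T_H(\Sigma^{r+1}M))\simeq\Omega\tE(T_A(\Sigma^{r+1}I\otimes\Lambda))\,.$$
Since $\Lambda$ is a perfect $R$-module, it is bounded below. For $r\gg0$ the augmentation $T_A(\Sigma^{r+1}I\otimes\Lambda)\to A$ is thus a $1$-connective map of connective algebras, and the last term vanishes. The final assertion follows from Theorem~\ref{thm:criterion}.
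\end{proof}

\subsection{Topological cyclic homology}
We use the integral $TC$ of \cite{DGM,NS}. Write $X^\wedge$ for the profinite completion of a spectrum $X$, and put $V(X)=\cofib(X\to X^\wedge)$. The spectrum $V(X)$ is rational, and it is $n$-connective if $X$ is. For an $n$-connective cyclotomic spectrum $X$ there is a fibre sequence
\begin{equation}\label{eq:TC}
TC(X)\too TC(X)^\wedge\too V(X)^{hS^1}
\end{equation}
by \cite[\S II.4]{NS}, and $TC(X)^\wedge$ is $(n-1)$-connective by \cite[\S2]{CMM}.

\begin{proposition}\label{prop:TC}
Let $\cC$ be smooth and proper. There is an integer $e$ with the following property. Let $A\to B$ be a $c$-connective map of connective algebras, $c\geq1$, and let $X=\fib(THH_\cC(A)\to THH_\cC(B))$. Then $V(X)^{tS^1}=0$, and $TC(X)$ is $(c-e-1)$-connective. In particular $TC_\cC$ is convergent.
\end{proposition}
\begin{proof}
The functor $THH\colon\Cat_R\to\Mod(THH(R))$ is symmetric monoidal. So $THH(\cC)$ is a perfect $THH(R)$-module, and it is $(-e)$-connective for some $e$. Moreover
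$$X\simeq THH(\cC)\otimes_{THH(R)}\fib(THH(A)\to THH(B))\,,$$
which is $(c-e)$-connective. If $V(X)^{tS^1}=0$, then $V(X)^{hS^1}\simeq\Sigma V(X)_{hS^1}$, and the estimate follows from \eqref{eq:TC}.

It remains to prove this vanishing, for which we adapt Goodwillie's argument for periodic cyclic homology \cite{Goodwillie}. Call a bounded below spectrum $Y$ with $S^1$-action {\em good} if $V(Y)^{tS^1}=0$. Good spectra are closed under extensions and retracts. If $Y$ maps to a tower of good spectra $Y_w$, and the connectivity of $Y\to Y_w$ tends to infinity, then $Y$ is good, because $V$, homotopy orbits and homotopy fixed points all commute with such limits. Finally, $Y\otimes_{\bbS}(S^1/C_w)_+$ is good for every bounded below $Y$ and every $w\geq1$: the relevant Tate spectrum is a shift of $V(Y)^{tC_w}$, and $V(Y)$ is rational.

By Z2) we may therefore assume that $A=B\times_{B\oplus\Sigma I}B$, with $I$ $1$-connective. Form this pullback in algebras with a decreasing $\bbN$-indexed filtration, placing $B$ in filtration $0$ and $\Sigma I$ in filtration $1$. We get a multiplicative filtration of $A$ with $F^1=I$ and $F^2=0$, whose associated graded algebra is $B\oplus I$. It induces an $S^1$-equivariant filtration of $THH_\cC(A)$ with $F^1=X$. On each tensor power of $A$, the term $F^w$ is an iterated extension of tensor products with at least $w$ factors $I$. Hence $F^wTHH_\cC(A)$ is $(w-e)$-connective.

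So it suffices to show that the graded pieces of weight $w\geq1$ are good. These are the weight components $THH(G)_w$, for the graded ring spectrum $G=\Lambda\otimes(B\oplus I)$, where $\cC=\Perf(\Lambda)$. The grading defines a map of graded ring spectra $G\to G\otimes_{\bbS}\bbS[t]$, whose target is graded by the powers of $t$. Its composite with $t\mapsto1$ is the identity. Since $THH(\bbS[t])_w\simeq\Sigma^\infty_+S^1/C_w$, this exhibits $THH(G)_w$ as an equivariant retract of $THH(G)\otimes_{\bbS}(S^1/C_w)_+$.
\end{proof}

\subsection{Main Theorem}
Let $\Kinf$ be the fibre of the cyclotomic trace $K\to TC$. It is a localizing invariant. The Dundas--Goodwillie--McCarthy theorem states that it is truncating; see \cite[Thm.~7.0.0.2]{DGM} and \cite[\S3]{LT}.

\begin{theorem}\label{thm:trace}
Let $\cC\in\Cat_R$ be smooth and proper. Then $\Kinf_\cC$ is truncating. Hence $\Kinf(\cC\otimes A)\to\Kinf(\cC\otimes B)$ is an equivalence for every nilpotent extension $A\to B$ of connective algebras.
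\end{theorem}
\begin{proof}
The invariant $K_\cC$ is convergent by \ref{lem:tame} and \ref{prop:convergent}, and $TC_\cC$ is convergent by \ref{prop:TC}. So $\Kinf_\cC$ is convergent. Now apply Proposition~\ref{prop:derivative} and Remark~\ref{rk:trunc}.
\end{proof}

\begin{corollary}
Let $\cC$ be smooth and proper, and let $A\to B$ be a nilpotent extension.
\begin{itemize}
\item[(1)] A class in $K_j(\cC\otimes B)$ lifts to $K_j(\cC\otimes A)$ if and only if its trace lifts to $TC_j(\cC\otimes A)$.
\item[(2)] If $R$ is a $\bbQ$-algebra, the relative $K$-theory of $\cC\otimes A\to\cC\otimes B$ is the suspension of its relative cyclic homology over $\bbQ$.
\item[(3)] If $R$ is an ordinary commutative ring, then $KH_\cC$ is truncating. In particular $KH(\cC\otimes A)\simeq KH(\cC\otimes B)$.
\end{itemize}
\end{corollary}
\begin{proof}
Item (1) is the Mayer--Vietoris sequence of the cartesian square. In (2), all the spectra $THH_\cC(-)$ are rational, so $TC_\cC=THH_\cC^{hS^1}$. By Proposition~\ref{prop:TC}, the invariant $THH_\cC^{tS^1}$ is truncating. Hence the relative terms of $TC_\cC$ and of $\Sigma(THH_\cC)_{hS^1}$ agree. In (3), the invariant $KH$ is truncating by \cite[Prop.~3.14]{LT}. The relative term of $KH_\cC$ for a map $f$ is a geometric realization of the relative terms of $K_\cC$ for the maps $f[t_1,\dots,t_n]$. So $KH_\cC$ is convergent, and Proposition~\ref{prop:derivative} applies.
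\end{proof}

\begin{remark}
Item (3) is not a formal consequence of $\bbA^1$-invariance. Efimov \cite{EfRig} proved that the universal finitary $\bbA^1$-invariant localizing invariant over $\bbQ[x]$ is not truncating.
\end{remark}

%-----------------------------------------------------------------------
\section{D\'evissage and homotopy invariance}
%-----------------------------------------------------------------------
The two theorems of this section hold for every tame invariant. By Lemma~\ref{lem:tame}, they apply to $K_\cC$ for $\cC$ smooth and proper.

\subsection{D\'evissage}
\begin{theorem}\label{thm:devissage}
Let $E$ be tame, and let $A\to B$ be a nilpotent extension of noetherian algebras. Then $E(\Coh(B))\to E(\Coh(A))$ is an equivalence.
\end{theorem}
\begin{proof}
We work in the setting (C), where $E$ is convergent by Proposition~\ref{prop:convergent}. Let $H$ and $H\oplus I$ be noetherian, with $I$ $c$-connective and $c\geq1$. Let $B^\odot$ be the algebra attached to the square $H\oplus I=H\times_{H\oplus\Sigma I}H$. By \eqref{eq:fibre}, the composite
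$$g\colon B^\odot\too H\oplus\Sigma I\too H$$
is $(c+1)$-connective. It is a retraction of $H\to B^\odot$. So the composite
$$E(\Coh(H))\too E(\Coh(B^\odot))\too E(\Coh(H))$$
is the identity, and the cofibre of the second map is the suspension of the cofibre of the first. Together with R2), this gives
$$\rho(H\oplus I\to H)\simeq\rho(H\to B^\odot)\simeq\Sigma\rho(g)\,.$$
By Lemma~\ref{lem:reduction}, $\kappa(c)\geq\kappa(c+1)+1$ for all $c\geq1$. Convergence now forces $\kappa(1)=\infty$. Thus $\rho(f)=0$ for every $1$-connective map $f$.

Applying this to $A\to\pi_0A$ and $B\to\pi_0B$, we reduce the theorem to the case of discrete algebras, and then to the case where the kernel $I$ has square zero. By Z1), $A=B\times_{B\oplus\Sigma I}B$. For the algebra $B^\odot$ of this square, R2) gives $\rho(A\to B)\simeq\rho(B\to B^\odot)$. The latter vanishes, because $B\to B^\odot$ is a section of the $1$-connective map $B^\odot\to\pi_0B^\odot=B$.
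\end{proof}

\begin{remark}\label{rk:support}
Let $A$ be a discrete noetherian algebra, and let $J$ be an ideal generated by central elements. Let $\Coh_J(A)\subset\Coh(A)$ consist of the modules whose homotopy groups are killed by a power of $J$. The Artin--Rees lemma gives the standard isomorphism $\colim_n\mathrm{Ext}^*_{A/J^n}(x,y)\simeq\mathrm{Ext}^*_A(x,y)$ for $x,y$ in the heart of $\Coh_J(A)$. Hence $\Coh_J(A)\simeq\colim_n\Coh(A/J^n)$. For tame $E$, Theorem~\ref{thm:devissage} then yields
$$E(\Coh(A/J))\stackrel{\sim}{\too}E(\Coh_J(A))\,.$$
\end{remark}

\subsection{Homotopy invariance}
\begin{theorem}\label{thm:homotopy}
Let $E$ be tame and let $A$ be noetherian. Then $E(\Coh(A))\to E(\Coh(A[t]))$ is an equivalence.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:devissage} we may assume that $A$ is discrete. Put $\cD=\Coh(A)$ and $s=t^{-1}$. By \S\ref{sub:loc} and Lemma~\ref{lem:poly}, the kernel of
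$$\cD\otimes\Perf(\bbP^1)\too\cD[t]=\Coh(A[t])$$
is $\Coh_{(s)}(A[s])$. Remark~\ref{rk:support} gives a cofibre sequence
$$E(\cD)\too E(\cD\otimes\Perf(\bbP^1))\too E(\cD[t])\,,$$
whose first map is induced by the structure sheaf of the point $s=0$. This sheaf is the cofibre of a map $\cO(-1)\to\cO$. Under \eqref{eq:P1} the first map is therefore $(\mathrm{id},-\mathrm{id})$. So the summand corresponding to $\cO$ maps to $E(\cD[t])$ by an equivalence.
\end{proof}

\begin{corollary}\label{cor:regular}
Let $R$ be a regular noetherian commutative ring, and let $\cC$ be a smooth and proper dg category over $R$. Then $K(\cC)\simeq K(\cC[t_1,\dots,t_n])$ for all $n$, and $K(\cC)\simeq KH(\cC)$. If $x\in R$ is such that $R/xR$ is regular, there is a fibre sequence
$$K(\cC\otimes R/xR)\too K(\cC)\too K(\cC\otimes R[x^{-1}])\,.$$
\end{corollary}
\begin{proof}
Over a regular noetherian ring, coherent and perfect modules coincide. The first assertion follows by applying Theorem~\ref{thm:homotopy} to $K_\cC$ and to the rings $R[t_1,\dots,t_n]$. It shows that the simplicial spectrum defining $KH(\cC)$ is constant. For the last assertion, $\Perf(R[x^{-1}])$ is the quotient of $\Perf(R)$ by $\Coh_{(x)}(R)$, and Remark~\ref{rk:support} applies.
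\end{proof}

\begin{remark}\label{rk:sharp}
Let $k$ be a field. The algebra $\Lambda=k[\epsilon]/(\epsilon^2)$ is proper, and the algebra $\Lambda=T_k(\Sigma^2k)$ is smooth. For a commutative $k$-algebra $A$, the lowest homotopy group of the fibre of $K(\Lambda\otimes A)\to K(A)$ is naturally isomorphic to $A$. It sits in degree $1$ in the first case and in degree $3$ in the second. So neither algebra has homotopy invariant $K$-theory.
\end{remark}

%-----------------------------------------------------------------------
\section{Noncommutative motives}
%-----------------------------------------------------------------------
Let $\cU\colon\Cat_R\to\Mot_R$ be the universal finitary localizing invariant \cite{BGT,HSS}. It is symmetric monoidal, and $\Hom(\cU(\cC),\cU(\cD))\simeq K(\cC\op\otimes\cD)$ when $\cC$ is smooth and proper. Recall that $\NMix(R)\subset\Mot_R$ is the thick subcategory generated by these $\cU(\cC)$. It is closed under tensor products and duals.

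\subsection{$\bbA^1$-localization}
\begin{corollary}\label{cor:A1}
Let $R$ be a regular noetherian commutative ring. The functor from $\NMix(R)$ to the category of $\bbA^1$-invariant localizing motives is fully faithful.
\end{corollary}
\begin{proof}
For $\cC$ and $\cD$ smooth and proper, the functor induces on mapping spectra the map $K(\cC\op\otimes\cD)\to KH(\cC\op\otimes\cD)$; see \cite{TabA1}. This is an equivalence by Corollary~\ref{cor:regular}. The claim extends to the thick subcategory which these objects generate.
\end{proof}

\subsection{Base change}
\begin{corollary}\label{cor:conservative}
Let $R\to R'$ be a nilpotent extension of connective $\mathbb{E}_\infty$-rings, for example $\bbS\to\bbZ$. Then the base change functor $\NMix(R)\to\NMix(R')$ is conservative.
\end{corollary}
\begin{proof}
Let $M\in\NMix(R)$ have zero base change. We show that $M=0$. Put $N=M^\vee\otimes M$, so that $K(N)=\End(M)$ and $N\otimes\cU(R')=0$.

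The invariant $THH$ extends to an exact functor from $\Mot_R$ to cyclotomic spectra, and the trace extends to a natural transformation of exact functors on $\Mot_R$. So the equivalence of Theorem~\ref{thm:trace} extends from the generators to all of $\NMix(R)$. It gives $\Kinf(N)\simeq\Kinf(N\otimes\cU(R'))=0$.

The $THH(R)$-module $THH(N)$ is perfect, and its base change to $THH(R')$ is zero. On $\pi_0$, the map $THH(R)\to THH(R')$ is $\pi_0R\to\pi_0R'$, which is surjective with nilpotent kernel. Nakayama's lemma, applied to the lowest homotopy group, shows that $THH(N)=0$. Hence $TC(N)=0$, and so $\End(M)=K(N)=0$.
\end{proof}

\begin{thebibliography}{00}

\bibitem{BaL} C.~Barwick, T.~Lawson, {\em Regularity of structured ring spectra and localization in $K$-theory}. Available at arXiv:1402.6038.

\bibitem{BGT} A.~Blumberg, D.~Gepner, G.~Tabuada, {\em A universal characterization of higher algebraic $K$-theory}, Geom. Topol. {\bf 17} (2013), 733--838.

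\bibitem{Bondarko} M.~Bondarko, {\em Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory {\bf 6} (2010), 387--504.

\bibitem{BuL} R.~Burklund, I.~Levy, {\em On the $K$-theory of regular coconnective algebras}, Selecta Math. {\bf 29} (2023).

\bibitem{CMM} D.~Clausen, A.~Mathew, M.~Morrow, {\em $K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. {\bf 34} (2021), 411--473.

\bibitem{CF} A.~C\'ordova Fedeli, {\em Topological Hochschild homology of adic rings}, Ph.D. thesis, University of Copenhagen, 2023.

\bibitem{DGM} B.~Dundas, T.~Goodwillie, R.~McCarthy, {\em The local structure of algebraic $K$-theory}, Algebra and Applications {\bf 18}, Springer, 2013.

\bibitem{EfLim} A.~Efimov, {\em Localizing invariants of inverse limits}. Available at arXiv:2502.04123.

\bibitem{EfRig} \bysame, {\em Rigidity of the category of localizing motives}. Available at arXiv:2510.17010.

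\bibitem{EfHeart} \bysame, {\em Theorem of the heart for Weibel's homotopy $K$-theory}. Available at arXiv:2603.08653.

\bibitem{ES} E.~Elmanto, V.~Sosnilo, {\em On nilpotent extensions of $\infty$-categories and the cyclotomic trace}, Int. Math. Res. Not. (2022).

\bibitem{Goodwillie} T.~Goodwillie, {\em Cyclic homology, derivations, and the free loopspace}, Topology {\bf 24} (1985), 187--215.

\bibitem{HNS} Y.~Harpaz, T.~Nikolaus, V.~Saunier, {\em Trace methods for stable categories I: the linear approximation of algebraic $K$-theory}. Preprint (2024).

\bibitem{HSS} M.~Hoyois, S.~Scherotzke, N.~Sibilla, {\em Higher traces, noncommutative motives, and the categorified Chern character}, Adv. Math. {\bf 309} (2017), 97--154.

\bibitem{KW} D.~Kasprowski, C.~Winges, {\em Algebraic $K$-theory of stable $\infty$-categories via binary complexes}, J. Topol. {\bf 12} (2019), 442--462.

\bibitem{Kontsevich} M.~Kontsevich, {\em Notes on motives in finite characteristic}. Available at arXiv:math/0702206.

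\bibitem{LMMT} M.~Land, A.~Mathew, L.~Meier, G.~Tamme, {\em Purity in chromatically localized algebraic $K$-theory}. Available at arXiv:2001.10425.

\bibitem{LT} M.~Land, G.~Tamme, {\em On the $K$-theory of pullbacks}, Ann. of Math. (2) {\bf 190} (2019), 877--930.

\bibitem{LT2} \bysame, {\em On the $K$-theory of pushouts}. Available at arXiv:2304.12812.

\bibitem{LS} I.~Levy, V.~Sosnilo, {\em $c$-structures and trace methods beyond connective rings}. Available at arXiv:2509.14774.

\bibitem{HA} J.~Lurie, {\em Higher algebra}, 2017.

\bibitem{SAG} \bysame, {\em Spectral algebraic geometry}, 2018.

\bibitem{NS} T.~Nikolaus, P.~Scholze, {\em On topological cyclic homology}, Acta Math. {\bf 221} (2018), 203--409.

\bibitem{Quillen} D.~Quillen, {\em Higher algebraic $K$-theory I}, Lecture Notes in Math. {\bf 341}, Springer, 1973, 85--147.

\bibitem{Raskin} S.~Raskin, {\em On the Dundas--Goodwillie--McCarthy theorem}. Available at arXiv:1807.06709.

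\bibitem{Matrix} G.~Tabuada, {\em Matrix invariants of spectral categories}, Int. Math. Res. Not. (2010).

\bibitem{TabA1} \bysame, {\em $\bbA^1$-homotopy theory of noncommutative motives}. Available at arXiv:1402.4432.

\end{thebibliography}
\end{document}
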